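\documentclass{amsart}
\usepackage{amssymb,amsmath}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{innerthm}{Theorem}
\newenvironment{introthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{Exotic Contactomorphisms of Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ we construct a Stein fillable contact structure on a hyperbolic integral homology sphere whose contact mapping class group contains a copy of $\Z^n$ made of formally trivial classes. This extends to irreducible manifolds a phenomenon that Fern\'andez and Mu\~noz-Ech\'aniz found on connected sums. Our method is to evaluate the Euler class of a loop of contact structures on tori. We prove that this number is the only obstruction to making the loop constant near a Legendrian knot of a given type, so that loops can be carried through hyperbolic Legendrian surgeries. The same number, computed in a filling, shows that the resulting loops are essential. We also obtain a Stein fillable hyperbolic manifold in which no Bennequin inequality holds for any knot type of infinite order in homology.
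\end{abstract}

\maketitle

\section{Introduction}

All manifolds are smooth and oriented. Contact structures are positive and cooriented, and contactomorphisms preserve coorientations. The letters $Y$ and $M$ stand for closed connected $3$-manifolds.

The \emph{contact mapping class group} of $(M,\xi)$ is $\pi_0\Cont(M,\xi)$. A contactomorphism $\varphi$ is \emph{smoothly trivial} if an isotopy $\varphi_t$ of diffeomorphisms joins the identity to $\varphi$. It is \emph{formally trivial} if this isotopy can be chosen so that the loop $(\varphi_t)_*\xi$ is contractible in the space of cooriented plane fields. It is \emph{exotic} if it is formally trivial but not contact isotopic to the identity.

We study the following problem: \emph{can an exotic contactomorphism of an irreducible $3$-manifold have infinite order in the contact mapping class group?} For hyperbolic manifolds there is a more basic question: can the contact mapping class group of a tight structure be infinite at all? A closed hyperbolic manifold has a finite smooth mapping class group, and by Colin, Giroux and Honda \cite{CGH} it carries only finitely many tight structures up to isotopy. One might therefore expect the answer to be no.

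Earlier results are consistent with that expectation. Eliashberg \cite{El} showed that the group is trivial for the tight $3$-sphere, and Min \cite{Min} showed that it is finite for the standard structures on lens spaces. Giroux and Massot \cite{GM} found nontrivial smoothly trivial classes on Legendrian circle bundles over surfaces of genus at least two; these have finite order. Vogel \cite{Vo} found nontrivial smoothly trivial classes in the overtwisted setting. The tight $S^1\times S^2$ has a smoothly trivial class of infinite order, studied by Gompf \cite{Go} and Ding--Geiges \cite{DG10}, but that class is not formally trivial. The first exotic contactomorphisms of infinite order are due to Fern\'andez and Mu\~noz-Ech\'aniz \cite{FM}. They are squares of Dehn twists along the neck of a connected sum, and they are detected by the family contact invariant of \cite{Mu}. These last two constructions both require an essential sphere.

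We answer both questions affirmatively. To our knowledge neither had been answered before.

\begin{introthm}{1}[cf.\ Theorem \ref{main.thm}]
For every $n\geq1$ there is a hyperbolic integral homology sphere $M$ with a Stein fillable contact structure $\xi$ such that $\pi_0\Cont(M,\xi)$ contains a subgroup isomorphic to $\Z^n$, all of whose elements are formally trivial.
\end{introthm}

Our approach comes from the work of Cahn and Chernov \cite{CC}. They showed that kinks added to a knot transverse to a vector field can be cancelled exactly when the Euler class of the orthogonal plane bundle takes the appropriate value on a torus swept out by a self-isotopy of the knot. Related criteria appear in \cite{Tc,DG09}. We keep the knot fixed and let the plane field move. A loop $\xi_t$ of contact structures on $Y$ is a plane bundle over $Y\times S^1$, and its Euler number on the torus $K\times S^1$ will be written $\rho(K)$. We call $\rho\in H^1(Y;\Z)$ the \emph{rotation class} of the loop.

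\begin{introthm}{2}[cf.\ Theorem \ref{constant.thm}]
A loop of contact structures on $Y$ is homotopic to a loop that is constant near some Legendrian knot of type $K$ if and only if $\rho(K)=0$.
\end{introthm}

The reason is as follows. A sufficiently stabilized Legendrian knot can follow the moving contact structure without leaving a fixed tube around $K$. When it returns, its numbers of positive and negative stabilizations have been shifted by an amount that $\rho(K)$ measures. If there is no shift, the knot traces out a loop, which can then be straightened.

A loop that is constant near a Legendrian knot survives Legendrian surgery on that knot. We can therefore begin with a twist along a sphere and destroy the sphere by a hyperbolic surgery. To see that the surviving loop is essential, we use the rotation class of a loop of symplectic forms on a filling $W$, which lies in $H^1(W;\Z)$.

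\begin{introthm}{3}[cf.\ Theorem \ref{vanishing.thm}]
Let $\lambda_t$ be a loop of Liouville forms on a compact connected $4$-manifold $W$ with connected boundary. If the induced loop of contact structures on $\partial W$ is contractible, then the rotation class of $\lambda_t$ vanishes in $H^1(W;\Z)$.
\end{introthm}

This says more than algebraic topology does when $H^1(W)\to H^1(\partial W)$ has a kernel, and we build such fillings from McDuff's domain with disconnected boundary \cite{Mc}. The proof applies Taubes's perturbation of the Seiberg--Witten equations to a family of symplectic forms, a technique due to Kronheimer \cite{Kr} and used more recently by Smirnov \cite{Sm}.

Theorem 2 also has a consequence that needs no gauge theory. In a hyperbolic manifold, two homotopic Legendrian knots have a well-defined relative rotation number $\rot(\Lambda',\Lambda)$, even if they are not null-homologous.

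\begin{introthm}{4}[cf.\ Theorem \ref{bennequin.thm}]
There is a Stein fillable hyperbolic $(M,\xi)$ with $b_1(M)=1$ and a smoothly trivial contactomorphism $\varphi$ with the following property. If a Legendrian knot $\Lambda$ has infinite order in $H_1(M)$, then the knots $\varphi^k(\Lambda)$ are isotopic as framed knots, while $\rot(\varphi^k(\Lambda),\Lambda)=km$ for some $m\neq0$.
\end{introthm}

So these knot types satisfy no inequality of the form $\tb+|\rot|\leq C$, where $\tb$ is the affine self-linking invariant \cite{Ch} of the contact framing. Such behavior was known in $S^1\times S^2$ \cite{DG10,CDL}. We do not know whether the structures in Theorems 1 and 4 can be chosen universally tight.

Section \ref{basic.sec} collects basic facts on loops of contact structures and of Liouville forms. Section \ref{rotation.sec} defines the rotation class and computes it for a loop supported in a $1$-handle. Theorems 2 and 3 are proved in Sections \ref{constant.sec} and \ref{vanishing.sec}. The examples of Theorems 4 and 1 are built in Sections \ref{first.sec} and \ref{exotic.sec}. An appendix states the results we quote.

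\section{Basic Properties of Loops of Contact Structures}\label{basic.sec}

Loops are smooth, parametrized by $t\in S^1=\R/\Z$, and based at $t=0$. Homotopies of loops fix the base point. Let $\cC(Y)$ be the space of contact structures on $Y$. The \emph{support} of a loop $\xi_t$ is the closure of the set of points at which $\xi_t\neq\xi_0$ for some $t$. Two loops with disjoint supports combine into a family parametrized by a torus, so they commute in $\pi_1\cC(Y)$.

For a loop $\xi_t$ based at $\xi$, Gray's theorem gives an isotopy $g_t$, $t\in[0,1]$, with $g_0=\mathrm{id}$ and $(g_t)_*\xi=\xi_t$. We call the contactomorphism $g_1$ the \emph{monodromy} of the loop.

\begin{prop}\label{monodromy.prop}
If $M$ is hyperbolic, then monodromy identifies $\pi_1(\cC(M),\xi)$ with the group of smoothly trivial classes in $\pi_0\Cont(M,\xi)$.
\end{prop}

\begin{proof}
By Gray's theorem with parameters, $g\mapsto g_*\xi$ is a Serre fibration from the identity component $\Diff_0(M)$ onto the component of $\xi$ in $\cC(M)$; see \cite{GM}. Its fiber is $\Cont(M,\xi)\cap\Diff_0(M)$. The total space is contractible by Theorem \ref{diff.thm}.
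\end{proof}

\begin{prop}\label{formal.prop}
If $M$ is an integral homology sphere, then the square of every loop of plane fields on $M$ is contractible.
\end{prop}

\begin{proof}
Trivialize $TM$, so that plane fields are maps $M\to S^2$. The obstructions to contracting a loop of such maps lie in $H^{k-1}(M;\pi_kS^2)$ for $k=2,3,4$. These groups are $0$, $0$ and $\Z/2$. Hence the fundamental group in question has order at most $2$.
\end{proof}

Let $W$ be a compact $4$-manifold with boundary $Y$. A \emph{Liouville form} on $W$ is a $1$-form $\lambda$ such that $d\lambda$ is symplectic, induces the orientation of $W$, and has Liouville vector field pointing outward along $Y$. The restriction $\alpha=\lambda|_Y$ is a contact form. The Liouville flow defines a collar $(-\varepsilon,0]\times Y$ on which $\lambda=e^s\alpha$. A loop $\lambda_t$ of Liouville forms has a \emph{boundary loop} $\ker(\lambda_t|_Y)$ in $\cC(Y)$.

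\begin{lem}\label{collar.lem}
Let $\lambda_t$ be a loop of Liouville forms based at $\lambda$. Let $\alpha'_t$ be a loop of contact forms based at $\lambda|_Y$, and suppose $\ker\alpha'_t$ is homotopic to the boundary loop of $\lambda_t$. Then $\lambda_t$ is homotopic to a loop of Liouville forms that equals $e^s\alpha'_t$ near $Y$, in the collar defined by $\lambda$.
\end{lem}

\begin{proof}
We make three deformations, each of which is constant at $t=0$.

First apply Gray's theorem, with $t$ as a parameter, to the given homotopy of boundary loops. Extend the resulting isotopies of $Y$ over $W$ and pull back $\lambda_t$. Now $\alpha'_t=e^{f_t}\lambda_t|_Y$ for functions $f_t$ with $f_0=0$.

Next, the completion of $(W,\lambda_t)$ contains the symplectization $\R\times Y$. For $u\in[0,1]$ the graph of $uf_t$ bounds a Liouville domain in the completion. Identify this domain with $W$, smoothly in $(t,u)$, by moving points along the Liouville flow. At $u=1$ we have $\lambda_t|_Y=\alpha'_t$.

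Finally, by uniqueness of collars with parameters, we can pull back by isotopies fixing $Y$ so that the Liouville collars of all the $\lambda_t$ agree near $Y$ with that of $\lambda$.
\end{proof}

\section{The Rotation Class and a Special Loop}\label{rotation.sec}

A loop $\xi_t$ on $Y$ defines an oriented plane bundle $\Xi$ over $Y\times S^1$. A loop $\omega_t$ of symplectic forms on a $4$-manifold $W$ defines a symplectic vector bundle $E$ over $W\times S^1$, with fiber $(T_xW,\omega_t)$ at $(x,t)$. Their \emph{rotation classes} $\rho\in H^1(Y;\Z)$ and $\rho\in H^1(W;\Z)$ are given on a closed curve $\gamma$ by
\[
\rho(\gamma)=\langle e(\Xi),[\gamma\times S^1]\rangle,
\qquad
\rho(\gamma)=\langle c_1(E),[\gamma\times S^1]\rangle .
\]
For a loop of Liouville forms we take $\omega_t=d\lambda_t$. Rotation classes are invariant under homotopy and additive under concatenation of loops. They commute with restriction to codimension zero submanifolds. Over $\partial W$ the bundle $E$ is the sum of $\Xi$ and a trivial complex line, so the rotation class of $\lambda_t$ restricts to that of its boundary loop.

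The following loop corresponds, on the boundary, to the square of the sphere twist of \cite{Go,DG10,FM}.

\begin{prop}\label{handle.prop}
Let $(W,\lambda)$ be obtained from a Liouville domain by attaching a Weinstein $1$-handle with cocore $C\cong B^3$. There is a loop of Liouville forms based at $\lambda$, constant outside a product neighborhood of $C$, whose rotation class is $\gamma\mapsto\pm2\,\gamma\cdot C$.
\end{prop}

\begin{proof}
The model handle \cite{We} lies in $\R^4$ with
\[
\lambda=2x_1\,dy_1+y_1\,dx_1+\tfrac12(x_2\,dy_2-y_2\,dx_2),
\]
and its core is on the $y_1$-axis. Write $v=(x_1,x_2,y_2)$. We may take the middle of the handle to be a cylinder $T=\{|y_1|\leq\delta,\ |v|\leq\varepsilon\}$, since the Liouville field is transverse to $\{|v|=\varepsilon\}$. The cocore is $T\cap\{y_1=0\}$.

Let $R_\theta\in SO(3)$ be the rotation of the $(x_2,y_2)$-plane through the angle $\theta$. It preserves $\lambda$. The loop $t\mapsto R_{4\pi t}$ is contractible in $SO(3)$. So there is a smooth map $A:[-\delta,\delta]\times S^1\to SO(3)$ with $A(y,0)=I$ for all $y$, with $A(y,t)=I$ for $y$ near $-\delta$, and with $A(y,t)=R_{4\pi t}$ for $y$ near $\delta$. Define diffeomorphisms of $T$ by
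\[
G_t(y_1,v)=(y_1,A(y_1,t)v).
\]
Put $\lambda_t=G_t^*\lambda$ on $T$ and $\lambda_t=\lambda$ elsewhere. Near both ends of $T$ the map $G_t$ preserves $\lambda$, so this is a smooth loop of Liouville forms.

We may assume that $\gamma$ meets $T$ only in segments that run along the core. Over such a segment times $S^1$, the differential $dG_t$ is a symplectic trivialization of $E$. At $y_1=-\delta$ it is the standard trivialization. At $y_1=\delta$ it differs from the standard one by the loop $\mathrm{diag}(1,e^{4\pi it})$ in $U(2)$, whose determinant has degree $2$. Over the rest of $\gamma$ we use a trivialization that is independent of $t$ and standard at the endpoints. Thus each passage through $T$ contributes $\pm2$ to $\rho(\gamma)$, according to its direction.
\end{proof}

\section{Loops That Are Constant Near a Legendrian Knot}\label{constant.sec}

Let $K\subset Y$ be an oriented knot with closed tubular neighborhood $V$. A \emph{core} of $V$ is an oriented knot in $\Int V$ that is isotopic to $K$ within $\Int V$. The stabilizations $S_\pm$ of a Legendrian knot are performed in a small neighborhood of it. They are well defined and commute up to Legendrian isotopy in that neighborhood, and they change $(\tb,\rot)$ by $(-1,\pm1)$.

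\begin{lem}\label{follow.lem}
Let $\xi_t$ be a loop based at $\xi$ with $\rho(K)=0$, regarded as a periodic family with $t\in\R$. Then there is a path $t(s)$ from $0$ to $1$ in $\R$ and a smooth family of cores $L'_s$ of $V$, $s\in[0,1]$, such that $L'_s$ is Legendrian for $\xi_{t(s)}$ and $L'_1=L'_0$.
\end{lem}

\begin{proof}
Let $\cL$ be the set of pairs $(t,\Lambda)$, where $t\in\R$ and $\Lambda$ is a $\xi_t$-Legendrian core of $V$. There are such pairs for every $t$. Write $p\sim q$ if the pairs $p$ and $q$ are joined by a smooth path in $\cL$.

Given a path $(t(s),\Lambda_s)$, Gray's theorem and the Legendrian isotopy extension theorem \cite{Ge} provide an isotopy $h_s$ of $Y$ with
\begin{equation}\label{h.eq}
h_0=\mathrm{id},\qquad (h_s)_*\xi_{t(0)}=\xi_{t(s)},\qquad h_s(\Lambda_0)=\Lambda_s .
\end{equation}
Applying $h_s$ to a small stabilization of $\Lambda_0$ shows that $p\sim q$ implies $S_\pm p\sim S_\pm q$. Hence we get an equivalence relation on $\cL$ by calling $p$ and $q$ \emph{stably equivalent} when $S_+^aS_-^bp\sim S_+^cS_-^dq$ for some $a,b,c,d\geq0$.

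Any two pairs with the same $t$ are stably equivalent, by Theorem \ref{FT.thm} applied to $(\Int V,\xi_t)$. By Gray's theorem, a pair over $t$ is joined by a path to pairs over all nearby values of $t$. Since $\R$ is connected, all pairs are stably equivalent. In particular, for a $\xi$-Legendrian core $\Lambda$ there are $a,b,c,d\geq0$ with
\begin{equation}\label{stable.eq}
(0,S_+^aS_-^b\Lambda)\sim(1,S_+^cS_-^d\Lambda).
\end{equation}

We now compare the two sides. Fix an orientation-preserving embedding of $V$ in $\R^3$, and let $\tb(t,\Lambda)$ be the self-linking number of the contact framing. The space $V\times S^1$ deformation retracts to the torus $K\times S^1$, on which $\Xi$ has Euler number $\rho(K)=0$. So $\Xi$ is trivial over $V\times S^1$. Let $\rot(t,\Lambda)$ be the rotation number in a fixed trivialization. Both functions are constant along paths in $\cL$, and both are unchanged when $t$ is replaced by $t+1$. Thus \eqref{stable.eq} gives $a+b=c+d$ and $a-b=c-d$, so $a=c$ and $b=d$. A path realizing \eqref{stable.eq} is the required family.
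\end{proof}

\begin{thm}\label{constant.thm}
A loop $\xi_t$ based at $\xi$ is homotopic to a loop whose support misses some $\xi$-Legendrian core of $V$ if and only if $\rho(K)=0$. In that case the support of the new loop can be taken inside the union of $V$ and the support of $\xi_t$.
\end{thm}

\begin{proof}
If the support misses a core $L$, then $\Xi$ is trivial over $L\times S^1$, so $\rho(K)=0$.

Conversely, suppose $\rho(K)=0$. Take the family of Lemma \ref{follow.lem} and put $L'=L'_0$. The loop $\xi_{t(s)}$ is homotopic to the given one, and we rename it $\xi_s$. Let $h_s$ be an isotopy as in \eqref{h.eq}. Then $h_1$ is a contactomorphism of $(Y,\xi)$ that preserves the oriented knot $L'$.

\emph{We may assume that $h_1$ is the identity near $L'$.} Identify a neighborhood of $L'$ with a neighborhood of the zero section in $J^1S^1$, with coordinates $(\theta,y,z)$ and contact form $dz-y\,d\theta$. After composing with the lift of an isotopy of $S^1$, the germ of $h_1$ fixes the zero section pointwise. Conjugating by the dilations $(\theta,y,z)\mapsto(\theta,uy,uz)$ and letting $u\to0$ deforms it to a germ
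\[
(\theta,y,z)\mapsto\bigl(\theta,\ c(\theta)y+c'(\theta)z,\ c(\theta)z\bigr),\qquad c>0 .
\]
Deforming $c$ linearly to $1$ then gives the identity. Cutting off contact Hamiltonians turns this deformation of germs into a contact isotopy of $(Y,\xi)$ preserving $L'$. We append it to $h_s$, which only adds a constant segment to the loop $\xi_s$.

Choose a standard neighborhood $U$ of $L'$ so small that $h_1|_U$ is the inclusion and $h_s(U)\subset\Int V$ for all $s$. Translation in $\theta$ is a contact action $r_s$ of $\R/\Z$ on $U$. Let $L=S_+L'\subset\Int U$. Let $U'\subset\Int U$ be a standard neighborhood of $L$, with its own contact circle action $r'_s$. For integers $j$ and $k$, the maps
\[
f_s=h_s\circ r_{js}\circ r'_{ks}:U'\longrightarrow\Int V
\]
form a loop of embeddings, based at the inclusion, with $f_s^*\xi_s=\xi$.

\emph{For suitable $j$ and $k$ this loop extends to a loop of diffeomorphisms of $V$ fixed near $\partial V$.} By isotopy extension, any loop of embeddings of $U'$ extends to a path $F_s$ of such diffeomorphisms. The end $F_1$ restricts to a diffeomorphism of the shell $V\setminus\Int U'\cong T^2\times I$ that fixes the boundary. Its isotopy class lies in $H_1(T^2)$, by Theorem \ref{diff.thm}, and this defines a homomorphism from the fundamental group of the space of embeddings to $H_1(T^2)$.

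The loop $r_s|_{U'}$ gives the Dehn twist along $\partial U$ in the direction of the contact longitude $\ell'$ of $L'$. The loop $r'_s$ gives the Dehn twist along $\partial U'$ in the direction of the contact longitude $\ell$ of $L$. So $f_s$ gives the class $x+j\ell'+k\ell$, where $x$ comes from $h_s|_{U'}$. The longitudes $\ell$ and $\ell'$ differ by one meridian, and hence form a basis of $H_1(T^2)$. Choose $j$ and $k$ so that the class vanishes. Then an isotopy of the shell closes $F_s$ up to a loop. We extend $f_s$ and $\xi_s$ by constant segments accordingly.

The loop $F_s$ is contractible by Theorem \ref{diff.thm}. Extend it by the identity to $Y$. Then $F_s^*\xi_s$ is homotopic to $\xi_s$, equals $\xi_s$ outside $V$, and equals $f_s^*\xi_s=\xi$ on $U'$.
\end{proof}

Note that the new loop is also constant near any further stabilization of $L$ made inside $U'$.

\begin{prop}\label{surgery.prop}
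Let $\lambda_t$ be a loop of Liouville forms on $W$. Suppose its boundary loop is homotopic to a loop $\xi'_t$ whose support misses a Legendrian link $L$. Let $W_L$ be obtained from $(W,\lambda_0)$ by attaching Weinstein $2$-handles along $L$. Then there is a loop of Liouville forms on $W_L$ whose restriction to $W$ is homotopic to $\lambda_t$. Its boundary loop agrees with $\xi'_t$ outside the attaching region and is constant on the rest of $\partial W_L$. Finitely many such loops with the same base point can be extended using the same handles.
\end{prop}

\begin{proof}
Choose a loop of contact forms $\alpha'_t$ for $\xi'_t$ that is based at $\lambda_0|_Y$ and constant near $L$. By Lemma \ref{collar.lem} we may assume that $\lambda_t=e^s\alpha'_t$ near $Y$. Then $\lambda_t=\lambda_0$ on a neighborhood of $L$ in $W$. Attach thin handles inside that neighborhood, and extend the loop over them by a constant loop.
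\end{proof}

\section{The Vanishing Theorem}\label{vanishing.sec}

We begin with closed manifolds.

\begin{prop}\label{closed.prop}
Let $X$ be a closed connected $4$-manifold with $b^+(X)\geq3$. Then every loop of symplectic forms on $X$ has rotation class zero.
\end{prop}

\begin{proof}
Let $\omega_t$ be the loop. Choose a loop $J_t$ of compatible almost complex structures, with associated metrics $g_t$. Let $\mathfrak s_t$ be the canonical spin$^c$ structure of $J_t$, and let $A_t$ be the canonical connection on its determinant line bundle $\Lambda^2_{\mathbb C}(TX,J_t)$. By Theorem \ref{taubes.thm} there is a loop of perturbations $\eta_t$ such that the Seiberg--Witten moduli space of $(g_t,\mathfrak s_t,\eta_t)$ is a single regular irreducible point, whose connection is $A_t$.

Regard the parameter circle as the boundary of a disk $D$, and extend $g_t$ to a family of metrics $g_z$, $z\in D$. Since $D$ is contractible, $\mathfrak s_0$ extends to a smooth family $\mathfrak t_z$ of spin$^c$ structures for these metrics. By continuity, $\mathfrak t_t$ is isomorphic to $\mathfrak s_t$ for each $t\in\partial D$. We do not need these isomorphisms to close up around the circle.

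Extend $\eta_t$ generically over $D$, and let $\cM\to D$ be the parametrized moduli space of $(g_z,\mathfrak t_z,\eta_z)$. The expected dimension for a canonical spin$^c$ structure is zero, and $b^+(X)>\dim D$. So by Theorem \ref{taubes.thm}, $\cM$ is a compact orientable surface whose boundary is the part lying over $\partial D$. There is exactly one regular solution over each $t\in\partial D$. Hence $\partial\cM$ is a single circle, mapped homeomorphically onto $\partial D$.

Fix a closed curve $\gamma$ in $X$. Define a continuous map
\[
H_\gamma:\cM\to U(1)
\]
by sending a solution $(z,[A,\Phi])$ to the holonomy around $\gamma$ of the connection $A$ on the determinant line bundle. Holonomy is unchanged by isomorphisms of line bundles with connection. So $H_\gamma$ is well defined, and its value over $t\in\partial D$ is the holonomy of $A_t$.

The $A_t$ are a loop of connections along the circles $\gamma\times\{t\}$ on the line bundle $\det E$ over the torus $\gamma\times S^1$. The degree of their holonomy, as a function of $t$, is up to sign the Chern number of that bundle, which is $\rho(\gamma)$. On the other hand, $\partial\cM$ is null-homologous in $\cM$, so $H_\gamma|_{\partial\cM}$ has degree zero. Hence $\rho(\gamma)=0$.
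\end{proof}

\begin{thm}\label{vanishing.thm}
Let $\lambda_t$ be a loop of Liouville forms on a compact connected $4$-manifold $W$ with connected boundary. If the boundary loop is contractible in $\cC(\partial W)$, then the rotation class of $\lambda_t$ is zero in $H^1(W;\Z)$.
\end{thm}

\begin{proof}
By Lemma \ref{collar.lem} we may assume that $\lambda_t$ is independent of $t$ near $\partial W$. In each of three disjoint Darboux balls in $\partial W$, take a Legendrian $(2,5)$-torus knot with $\tb=3$ and attach a Weinstein handle along it. This creates three pairwise orthogonal homology classes of square $2$. Now close up the manifold with a concave filling, using Theorem \ref{fillings.thm}. We obtain a closed manifold $X\supset W$ with $b^+(X)\geq3$. The loop $d\lambda_t$ extends to a loop of symplectic forms on $X$ that is constant outside $W$. Its rotation class vanishes by Proposition \ref{closed.prop}, and so does the restriction of that class to $W$.
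\end{proof}

\section{Examples with Unbounded Rotation Numbers}\label{first.sec}

Let $(M,\xi)$ be hyperbolic, and let $a:S^1\times[0,1]\to M$ be a homotopy between oriented Legendrian knots $\Lambda$ and $\Lambda'$. Their velocity vectors give a section of $a^*\xi$ over the boundary of the annulus. Let $\rot(\Lambda',\Lambda)$ be the relative Euler number of this section. Two choices of $a$ differ by a map of a torus to $M$. Abelian subgroups of $\pi_1M$ are cyclic and $M$ is aspherical, so such a torus is null-homologous. Thus $\rot(\Lambda',\Lambda)$ is independent of $a$; compare \cite{CC}. It is additive, and it vanishes when the two knots are Legendrian isotopic.

\begin{thm}\label{bennequin.thm}
There is a Stein fillable hyperbolic $(M,\xi)$ with $b_1(M)=1$ and a smoothly trivial contactomorphism $\varphi$ with the following property. For every Legendrian knot $\Lambda$ of infinite order in $H_1(M)$, the knots $\varphi^k(\Lambda)$ are isotopic as framed knots, and $\rot(\varphi^k(\Lambda),\Lambda)=km$ for some $m\neq0$. In particular they are pairwise not Legendrian isotopic.
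\end{thm}

\begin{proof}
Let $W=S^1\times B^3$ be the standard ball with one Weinstein $1$-handle, and take the loop of Proposition \ref{handle.prop}. By Theorem \ref{myers.thm} there is a null-homotopic hyperbolic knot $K$ in $S^1\times S^2$. Since $\rho(K)=0$, Theorem \ref{constant.thm} makes the boundary loop constant near a Legendrian knot $L$ of type $K$. Stabilize $L$ inside that neighborhood until the Legendrian surgery coefficient is negative and the surgered manifold $M=\partial W_L$ is hyperbolic. Then $M$ is Stein fillable and $b_1(M)=1$.

Proposition \ref{surgery.prop} gives a loop on $W_L$. Its rotation class is nonzero, because its restriction to $W$ is nonzero. The map $H^1(W_L)\to H^1(M)$ is injective, since $H^1(W_L,M)\cong H_3(W_L)=0$. So the boundary loop $\xi_t$ has rotation class $\rho\neq0$ in $H^1(M;\Z)\cong\Z$, and $\rho(\Lambda)\neq0$ for every $\Lambda$ of infinite order in homology.

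Let $g_t$ be a Gray isotopy for $\xi_t$, and put $\varphi=g_1$. The isotopy $g_t$ carries $\Lambda$ with its contact framing to $\varphi(\Lambda)$ with its contact framing. Consider the torus in $M\times S^1$ made of two annuli. The first is swept out by $g_t(\Lambda)\times\{t\}$, and the second is the track of $g_t(\Lambda)$ in $M\times\{0\}$, traversed backwards. This torus is homotopic to $\Lambda\times S^1$. On the first annulus the velocity vectors form a nowhere-zero section of $\Xi$. On the second they have relative Euler number $\pm\rot(\varphi(\Lambda),\Lambda)$. Therefore $\rot(\varphi(\Lambda),\Lambda)=\pm\rho(\Lambda)$, with a universal sign. Applying this to each $\varphi^j(\Lambda)$ and adding proves the theorem.
\end{proof}

\section{Examples of Exotic Contactomorphisms}\label{exotic.sec}

The contactomorphism of the last section is detected by the rotation class on $M$, so it is not formally trivial. We now arrange for the rotation class to be nonzero in a filling but zero on its boundary.

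\begin{lem}\label{semifilling.lem}
For every $n\geq1$ there is a connected Liouville domain $W'$ with $n+1$ boundary components $Y_0,\dots,Y_n$, each of which is a Stein fillable integral homology sphere.
\end{lem}

\begin{proof}
Take $n$ copies of McDuff's domain with two boundary components (Theorem \ref{fillings.thm}). Join one boundary component from each copy using $n-1$ Weinstein $1$-handles. The result is connected and has $n+1$ boundary components. It remains to show that Legendrian surgeries can turn any closed connected contact $3$-manifold into a Stein fillable homology sphere.

By Theorem \ref{fillings.thm}, the manifold is obtained by contact $(\pm1)$-surgery on a Legendrian link in $S^3$. Legendrian surgery on push-offs of the $(+1)$-components cancels those components. What remains is Legendrian surgery on a link in $S^3$, with some linking matrix $B$. For each component of this link take a small Legendrian meridian. By tying in a local positive torus knot and then stabilizing, arrange that each meridian has $\tb=1$. Legendrian surgery on these knots produces the linking matrix
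$\left(\begin{smallmatrix}B&I\\ I&0\end{smallmatrix}\right)$,
which is unimodular. The result is a homology sphere obtained by Legendrian surgery on a link in $S^3$, so it is Stein fillable.
\end{proof}

For $i=1,\dots,n$, attach to $W'$ a Weinstein $1$-handle $H_i$ joining $Y_0$ to $Y_i$. Attach $n$ further $1$-handles with both feet on $Y_0$. Call the result $W$. Its boundary is the Stein fillable manifold
\[
Y=Y_0'\,\#\,Y_1\,\#\cdots\#\,Y_n,\qquad Y_0'=Y_0\,\#\,n(S^1\times S^2),
\]
and $H_1(Y)\cong\Z^n$.

Let $\lambda^i_t$ be the loop of Proposition \ref{handle.prop} for the handle $H_i$, and let $\rho_i\in H^1(W;\Z)$ be its rotation class. Its boundary loop is supported in a collar $Z_i\cong S^2\times I$ of the belt sphere of $H_i$. These classes have two properties.
\begin{enumerate}
\item[(a)] The $\rho_i$ are linearly independent. Indeed, $W'$ is connected, so the core of $H_j$ closes up in $W'$ to a curve $\gamma_j$, and $\rho_i(\gamma_j)=\pm2\delta_{ij}$.
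\item[(b)] Each $\rho_i$ restricts to zero on $Y$, because the belt sphere of $H_i$ separates $Y$.
\end{enumerate}

\begin{lem}\label{link.lem}
There is a hyperbolic link $K_1\cup\dots\cup K_n$ in $Y$ whose components form a basis of $H_1(Y)$, with $K_i\cap Z_j=\emptyset$ for $i\neq j$.
\end{lem}

\begin{proof}
Start with any link that has the last two properties and in which $K_i$ meets $Z_i$ in four arcs of the form $\{\mathrm{pt}\}\times I$. Removing the interiors of the $Z_i$ leaves $n+1$ compact pieces, and the link meets every boundary sphere of every piece in four points. By Theorem \ref{myers.thm}, the tangle in each piece is homotopic, with its endpoints fixed, to a tangle with excellent exterior. These homotopies preserve both properties.

The exterior of the new link is obtained by gluing the tangle exteriors along four-holed spheres. The meridians of the arcs are essential curves in the boundaries of the tangle exteriors, and those boundaries are incompressible. Hence the four-holed spheres and the annuli complementary to them are incompressible. By Theorem \ref{myers.thm} the link exterior is excellent, and so the link is hyperbolic.
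\end{proof}

\begin{thm}\label{main.thm}
For every $n\geq1$ there is a hyperbolic integral homology sphere $M$ with a Stein fillable contact structure $\xi$ such that $\pi_0\Cont(M,\xi)$ contains a subgroup isomorphic to $\Z^n$, all of whose elements are formally trivial.
\end{thm}

\begin{proof}
\emph{The manifold.} Take the link of Lemma \ref{link.lem}. Choose disjoint tubular neighborhoods $V_i$ of the $K_i$, with $V_i\cap Z_j=\emptyset$ for $i\neq j$. By (b) we have $\rho_i(K_i)=0$. So Theorem \ref{constant.thm} deforms the boundary loop of $\lambda^i_t$ to a loop that is supported in $Z_i\cup V_i$ and is constant near a Legendrian core $L_i$ of $V_i$. The sets $Z_i\cup V_i$ are pairwise disjoint. Thus each of the $n$ new loops is constant near the whole link $L=L_1\cup\dots\cup L_n$.

Stabilize every $L_i$ many times inside the region where the loops are constant. By Theorem \ref{myers.thm} we may then assume that $M=\partial W_L$ is hyperbolic. Its contact structure $\xi$ is obtained from $Y$ by Legendrian surgery, so it is Stein fillable.

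The $L_i$ form a basis of $H_1(Y)$. By Poincar\'e duality there are closed surfaces in $Y$ meeting them with algebraic intersection numbers $\delta_{ij}$. Hence the meridians are null-homologous in the exterior of $L$, and the first homology of the exterior is identified with $H_1(Y)$. The surgery curves are longitudes, so they represent a basis of this group. Therefore $H_1(M)=0$.

\emph{The loops.} By Proposition \ref{surgery.prop} we get loops $\hat\lambda^i_t$ of Liouville forms on $W_L$ with a common base point. The rotation class $\hat\rho_i$ of $\hat\lambda^i_t$ restricts to $\rho_i$ on $W$, so the $\hat\rho_i$ are linearly independent by (a). Let $\zeta_i\in\pi_1(\cC(M),\xi)$ be the class of the boundary loop of $\hat\lambda^i_t$. These boundary loops have disjoint supports, so the $\zeta_i$ commute.

Suppose that $\zeta_1^{k_1}\cdots\zeta_n^{k_n}=1$. The corresponding concatenation of the loops $\hat\lambda^i_t$ then has contractible boundary loop. Theorem \ref{vanishing.thm} gives $\sum k_i\hat\rho_i=0$, so all the $k_i$ vanish. Thus the $\zeta_i$ generate a free abelian group of rank $n$.

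\emph{The contactomorphisms.} By Proposition \ref{monodromy.prop}, the monodromies of $\zeta_1^2,\dots,\zeta_n^2$ generate a copy of $\Z^n$ in $\pi_0\Cont(M,\xi)$. Every element of this subgroup is the monodromy of the square of a loop. By Proposition \ref{formal.prop} such a square is contractible as a loop of plane fields, so its monodromy is formally trivial.
\end{proof}

\section{Appendix: Results Used in the Proofs}

\subsection*{Stable isotopy of Legendrian knots}

\begin{thm}[Fuchs--Tabachnikov \cite{FT}, Ding--Geiges \cite{DG09}]\label{FT.thm}
If two oriented Legendrian knots in a contact $3$-manifold are smoothly isotopic, then some iterated stabilization of the first is Legendrian isotopic to some iterated stabilization of the second.
\end{thm}

The proof takes place in a neighborhood of the smooth isotopy, so the manifold need not be closed.

\subsection*{Diffeomorphism groups and hyperbolic links}

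\begin{thm}[Hatcher \cite{Ha76,Ha83}, Gabai \cite{Ga}]\label{diff.thm}
The group of diffeomorphisms of $S^1\times D^2$ fixing the boundary is contractible. The group of isotopy classes of diffeomorphisms of $T^2\times I$ fixing the boundary is $H_1(T^2)$, where a class corresponds to the Dehn twist along $T^2\times\{\frac12\}$ in that direction. If $M$ is closed and hyperbolic, then $\Diff_0(M)$ is contractible.
\end{thm}

A compact $3$-manifold other than a ball is \emph{excellent} if it is Haken, has incompressible boundary, and contains no essential annulus or torus.

\begin{thm}[Myers \cite{My}, Thurston \cite{Th}]\label{myers.thm}\leavevmode
\begin{enumerate}
\item Let $J$ be a nonempty compact proper $1$-submanifold of a compact connected $3$-manifold, meeting each boundary sphere in at least two points. Then $J$ is homotopic, with $\partial J$ fixed, to a $1$-submanifold with excellent exterior.
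\item Let a connected manifold be obtained by gluing excellent manifolds along subsurfaces of their boundaries. Suppose each component of these subsurfaces has negative Euler characteristic, and that the subsurfaces and their complements in the boundaries are incompressible. Then the manifold is excellent.
\item A link with excellent exterior is hyperbolic. After excluding finitely many slopes on each component, every Dehn surgery on it is hyperbolic.
\end{enumerate}
\end{thm}

\subsection*{Symplectic fillings}

\begin{thm}\label{fillings.thm}\leavevmode
\begin{enumerate}
\item \emph{(McDuff \cite{Mc})} There is a connected $4$-dimensional Liouville domain with two boundary components.
\item \emph{(Etnyre--Honda \cite{EH})} Every closed contact $3$-manifold has a concave symplectic filling. Consequently every $4$-dimensional Liouville domain embeds in a closed symplectic manifold.
\item \emph{(Ding--Geiges \cite{DG04})} Every closed connected contact $3$-manifold is obtained by contact $(\pm1)$-surgery on a Legendrian link in the tight $S^3$. A contact $(+1)$-surgery is cancelled by Legendrian surgery on a Legendrian push-off.
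\item \emph{(Weinstein \cite{We}, Eliashberg; see \cite{CE})} Attaching Weinstein handles to a Liouville domain gives a Liouville domain. Contact connected sum and Legendrian surgery preserve Stein fillability.
\end{enumerate}
\end{thm}

\subsection*{The Seiberg--Witten equations}

\begin{thm}\label{taubes.thm}
Let $X$ be a closed connected $4$-manifold.
\begin{enumerate}
\item \emph{(Taubes \cite{Ta}; see \cite{HT}, and \cite{Kr,Sm} for families)} Let $\omega$ be a symplectic form with compatible almost complex structure $J$, and let $A_J$ be the canonical connection on the determinant line of the canonical spin$^c$ structure. Perturb the Seiberg--Witten equations for this structure by $F^+_{A_J}-ir\omega$. For large $r$ there is exactly one solution up to gauge. It is irreducible and regular, and its connection is $A_J$. One value of $r$ works for all members of a compact family of pairs $(\omega,J)$.
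\item \emph{(See \cite{LL})} Consider a smooth family of metrics and spin$^c$ structures over a disk $D$, with $\dim D<b^+(X)$ and expected dimension $d$. Suppose perturbations are given over $\partial D$ for which all solutions are irreducible and regular. Then for a generic extension of the perturbations over $D$, the parametrized moduli space is a compact orientable manifold of dimension $d+\dim D$, and its boundary is the part lying over $\partial D$.
\end{enumerate}
\end{thm}

\end{document}
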